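\documentclass[12pt]{article}
\usepackage{latexsym, amsmath, amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{{\bf Proof:}}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\Pf}{\mathop{\rm Pf}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\begin{document}

\title{Finding All Relations of Bounded Degree Among Perfect Matchings
by Graphical Condensation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use graphical condensation to determine the polynomial relations among
the perfect matchings of an arbitrary graph. For each fixed $r$, over the
rationals or any fixed prime field, a deterministic polynomial-time algorithm
finds a basis for the polynomials of degree at most $r$ that vanish on every
perfect matching. The case $r=1$ is a theorem of Lov\'asz. The algorithm
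constructs one short list of edge weightings that tests every identity of
bounded degree among the Pfaffians of a graph and its subgraphs with boundedly
many vertices deleted. Applications include matchings subject to nonlinear
congruences, the linearization of nonlinear costs, and the determination of
all condensation identities of bounded size that hold in a given plane graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

A {\it matching\/} of a graph $G=(V,E)$ will always mean a perfect matching.
We identify it with its incidence vector $\xi\in\{0,1\}^E$. A {\it relation\/}
of $G$ is a multilinear polynomial in the variables $\xi_e$ that vanishes at
every matching. The relations of degree 1 can be found in polynomial time.
This was shown over $\Q$ in~\cite{elp} and over every field in~\cite{lovasz},
by means of the decomposition of a graph into bricks and braces. Relations of
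higher degree matter for enumeration. For instance, the sign of a matching in a
Pfaffian is given by a quadratic polynomial, and Kasteleyn's method applies
exactly when that polynomial agrees modulo 2 with a linear one on all matchings.

A second kind of relation involves weighted sums $W$ of matchings.
In~\cite{kuo}, Kuo proved identities such as
\[ W(G)W(G-\{a,b,c,d\})=W(G-\{a,b\})W(G-\{c,d\})+W(G-\{a,d\})W(G-\{b,c\}) \]
for suitably placed vertices of a plane bipartite graph. Pfaffian forms of these
{\it condensation identities\/} appear in~\cite{kuo2} and~\cite{ciucu}. They hold
in every plane graph, but a particular graph may satisfy many more, and one would
like to find them all.

Both kinds of relation can be tested by substituting random weights.
The published deterministic algorithms beyond degree 1 that we know of treat
special cases. Among them are the sign polynomial of a bipartite
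graph~\cite{mccuaig,rst}, rational quadratic polynomials on complete bipartite
graphs~\cite{kp}, and the equality of all principal minors of two
matrices~\cite{cggr}. For the sign polynomial of a general graph, a randomized
algorithm is given in~\cite{ps}.

This article finds both kinds of relation deterministically, for all graphs and
every fixed degree. No decomposition of the graph is used. We view condensation
as the rule by which the inverse of the Tutte matrix changes when one edge weight
changes. Suppose that at some weighting all small submatrices of this inverse have
their generic ranks. We show that any given polynomial in boundedly many entries
can then be made nonzero by changing boundedly many weights, unless it vanishes
identically. The main results are stated in Section~\ref{sec:rel} and proved in
Sections~\ref{sec:closed} and~\ref{sec:test}. The applications follow.

The results have two limitations. The exponent in the running time comes from a
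compactness argument, and we give no bound for it. Also, we do not optimize a weight
subject to a constraint, and we do not solve the Exact Matching problem
(see~\cite{goel}), which would require unbounded degree.

\section{Relations Among Matchings of Arbitrary Graphs}\label{sec:rel}

We begin with some notation. Let $\F$ be $\Q$ or a fixed prime field $\F_p$, and
let $\kk$ be its algebraic closure. Let $G$ be a simple graph that has a matching,
and order its vertices. The {\it Tutte matrix\/} $A(x)$ is the alternating matrix
with $A_{uv}=x_{uv}$ for each edge $uv$ with $u<v$, and with zeros at the non-edges.
Put
\[ f(x)=\Pf A(x)=\sum_M {\rm sgn}(M)\,x^M, \qquad B(x)=A(x)^{-1}. \]
For a set $U$ of an even number of vertices, Jacobi's identity for Pfaffians reads
\begin{equation}\label{eq:jacobi}
\Pf A_{V\setminus U}=\pm f\cdot \Pf B_U ,
\end{equation}
where the subscripts denote principal submatrices. An {\it expression of degree
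$r$\/} is a polynomial over $\kk$ of total degree at most $r$ in the weights $x_e$
and the entries $B_{uv}(x)$. We regard it as a rational function of $x$.

\begin{theorem}[Test Set Theorem]\label{thm:test}
Fix $\F$ and $r$. There is a deterministic polynomial-time algorithm that, given $G$,
lists a set $H$ of weightings at which $f\neq0$, such that every expression of degree
$r$ vanishing on $H$ vanishes identically. The weights lie in $\Q$ or in a finite
extension of $\F_p$.
\end{theorem}

\begin{theorem}\label{thm:rel}
Fix $\F$ and $r$. Given $G$, one can do the following in deterministic polynomial time.
\begin{enumerate}
\item Find a basis for the relations of $G$ over $\F$ of degree at most $r$.
\item Given a polynomial $q$ over $\F$ of degree at most $r$, find a matching $M$ with
$q(M)\ne0$, or determine that there is none.
\end{enumerate}
\end{theorem}

\begin{proof}
We deduce this from Theorem~\ref{thm:test}. For $q=\sum_{|F|\le r}q_F\,\xi^F$, let
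\[ g_q(x)=\sum_M {\rm sgn}(M)\,q(M)\,x^M=\sum_F q_F\,x^F\,\partial_F f(x), \]
where $\partial_F$ differentiates once in each $x_e$ with $e\in F$. Then $q$ is a
relation if and only if $g_q=0$. The derivative $\partial_Ff$ is zero unless the edges
of $F$ are disjoint. In that case it is, up to a known sign, the Pfaffian of $A$ with
their ends deleted. By~(\ref{eq:jacobi}), $g_q/f$ is an expression of degree $2r$.
So $q$ is a relation if and only if $g_q$ vanishes on the test set for degree $2r$.
This is an explicit linear system in the $q_F$, which we solve over $\F$.

For the second part, suppose $q$ is not a relation. Examine the edges in turn, and
delete an edge whenever the remaining graph still has a matching with $q\neq0$.
The edges that survive form such a matching.
\end{proof}

Next we describe condensation in the form we need. Let $\Omega$ and $T$ be finite sets.
We call the elements of $T$ {\it sites}. Each site $m$ has two {\it ports\/} $m_1$ and
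$m_2$, and the elements of $\Omega$ count as further ports. Let $C$ be an alternating
matrix indexed by the ports. For $y=(y_m)_{m\in T}$, let $Y$ be the alternating matrix
with $Y_{m_1m_2}=y_m=-Y_{m_2m_1}$ and all other entries zero, and define
\[ C(y)=(I+CY)^{-1}C . \]
We have $C(y)(y')=C(y+y')$. If $y_m$ is the only nonzero coordinate, then
\begin{equation}\label{eq:cond}
C(y)_{ab}=C_{ab}+t\,(C_{am_1}C_{m_2b}-C_{am_2}C_{m_1b}),
\end{equation}
where $t=-y_m/(1-y_mC_{m_1m_2})$.

In a graph, the sites are the edges, their ports are their ends, and $C$ consists of
the corresponding entries of $B(x)$. Then $C(y)$ consists of the same entries of
$B(x+y)$. By~(\ref{eq:jacobi}), formula~(\ref{eq:cond}) amounts to the Pfaffian
condensation identity for the four vertices $a,b,m_1,m_2$.

For $I\subseteq T$, let $y_I$ have independent indeterminates on $I$ and zeros elsewhere.

\begin{theorem}\label{thm:local}
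Let $P$ be a polynomial over $\kk$ in the entries of an alternating $\Omega\times\Omega$
matrix. There is an integer $N$ with the following property. Let $T$ be any finite set,
and let $C$ have entries in an extension of $\kk$. Suppose that each submatrix of $C$
with at most $N$ rows and $N$ columns has the same rank as the corresponding submatrix
of $C(y_T)$. If $P$ is nonzero at $C(y_T)$, then $P$ is nonzero at $C(y_I)$ for some $I$
with $|I|\le N$.
\end{theorem}

A simple example shows why the ranks matter. Let $\Omega=\{\alpha,\omega\}$ and
$T=\{1,\dots,n\}$. Put a 1 in the positions $(\alpha,1_1)$, $(j_2,(j+1)_1)$ and
$(n_2,\omega)$, and let $C$ be the alternating matrix with no other entries.
Then $C(y)_{\alpha\omega}=\pm y_1\cdots y_n$, so every site is needed. Here the entry
in position $((j-1)_2,(j+1)_1)$ vanishes for $C$ but not for $C(y_T)$.

\section{Varieties Closed Under Condensation}\label{sec:closed}

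In this section we prove Theorem~\ref{thm:local}. Varieties and transcendence degrees
are taken over $\kk$.

\subsection{Passing to a Limit}

A {\it frame\/} on an ordered set of sites is an alternating matrix indexed by $\Omega$
and the ports of those sites, with the $2\times2$ diagonal block of each site left out.
The frames on $n$ sites form an affine space. Let $V_j$ be the plane spanned by the ports
of $j$. We view the block $C_{jl}$ as a bilinear form on $V_j\times V_l$, and write
$C(u,v)$ for its values. The restriction of $C$ to $\Omega$ and a set $S$ of sites is $C_S$.

To {\it delete\/} a site is to drop its rows and columns. To {\it condense\/} the site $m$
with parameter $t$ is to apply~(\ref{eq:cond}) and then delete $m$. This is a polynomial
map, it commutes with the deletion of other sites, and for $t=0$ it is the deletion of $m$.
It is unchanged if $(m_1,m_2)$ is replaced by another basis of $V_m$ of determinant 1.

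\begin{lemma}\label{lem:limit}
If Theorem~\ref{thm:local} fails for $P$, then there are irreducible varieties $X_n$ of
frames on $n$ sites, for all $n\ge0$, with the following properties.
\begin{enumerate}
\item[(a)] Condensing any site gives a dominant map $X_{n+1}\times\mathbb{A}^1\to X_n$.
\item[(b)] Deleting any site maps $X_{n+1}$ into a proper closed subset of $X_n$.
\item[(c)] Consider a minor whose rows and columns lie at disjoint sets of sites. If it
vanishes on the image of some $X_{n'}$ under the deletion of $n'-n$ specified sites,
then it vanishes on $X_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $N$ take a counterexample. The rank of a submatrix of $C(y_I)$ lies between its
ranks for $I=\emptyset$ and $I=T$. So for submatrices of size at most $N$ it does not
depend on $I$. Replace $T$ by a minimal $I$ for which $P$ is nonzero. Then $|T|>N$, and
$P$ is nonzero at $C(y_T)$ but zero at every $C(y_{T\setminus m})$. Order $T$, and for
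$Z\subseteq T$ let $C^Z$ be the frame on $Z$ obtained from $C(y_{T\setminus Z})$.

List the countably many polynomials over $\kk$ on all the spaces of frames. By Ramsey's
theorem, for each $\nu$ there is a counterexample with $N\ge\nu$ containing a set $Z_\nu$
of $\nu$ sites with this property: each of the first $\nu$ polynomials vanishes at $C^Z$
either for all $Z\subseteq Z_\nu$ of the appropriate size or for none. Pass to a subsequence
along which the alternative is eventually constant for each polynomial. The polynomials on
frames with $n$ sites that eventually vanish form a prime ideal. Let $X_n$ be its variety.

For $m\in Z$, the frame $C^{Z\setminus m}$ is obtained from $C^Z$ by condensing $m$ with a
parameter transcendental over the entries of $C^Z$. So a polynomial vanishes on $X_n$ if
and only if its pullback vanishes on $X_{n+1}\times\mathbb{A}^1$. This proves (a).
The independence of the ranks from $I$ gives (c).

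Taking $t=0$ shows that deletion maps $X_{n+1}$ into $X_n$. For $n=0$ the map is not
dominant, since $P$ vanishes on its image but not on $X_0$. Suppose the deletion of $m$
were dominant for some $n$. Following it by the condensation of all the other sites would
give a dominant map to $X_0$. But this map factors through the deletion $X_1\to X_0$.
This proves (b).
\end{proof}

We will show that no such sequence $X_n$ exists.

\subsection{A Counting Inequality}

Consider the following two conditions on an integer $a\geq0$.
\begin{enumerate}
\item[(U)] There is a $p$ such that the following holds whenever $C$ is a generic point of
some $X_n$, and $j<l$ are sites with at least $p$ sites before $j$ and $p$ sites after $l$.
Once the sites between $j$ and $l$ are deleted, $C_{jl}$ has transcendence degree at most
$a$ over the other entries.
\item[(L)] $\dim X_n\ge a\binom n2-O(n)$.
\end{enumerate}

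\begin{lemma}\label{lem:count}
No integer $a$ satisfies both {\rm (U)} and {\rm (L)}.
\end{lemma}

\begin{proof}
Let $d(n)=\dim X_n$. For a generic $C\in X_n$, let $h(i,k)$ be the transcendence degree of
its restriction to the first $i$ and the last $k$ sites. Then $h(i,k)=d(n)$ when $i+k=n$,
and by (b), $h(i,k)\le d(n-1)-1$ when $i+k=n-1$. Transcendence degree is submodular, so
(U) gives
\[ h(i+1,k+1)-h(i,k+1)\le h(i+1,k)-h(i,k)+a \]
for $i,k\ge p$ and $i+k+2\le n$. Letting $k$ run from $p$ to $n-i-2$, we obtain
\[ h(i+1,p)-h(i,p)\ge d(n)-d(n-1)+1-a(n-i-1-p). \]
Now sum over the $s=n-2p$ values $p\le i<n-p$. The left sides add up to at most $d(n)$, so
\[ d(n)\ge s\,\bigl(d(n)-d(n-1)+1\bigr)-a\binom s2 . \]
Put $\psi(n)=d(n)-a\binom n2+a\binom{2p}2$. Since
$s(n-1)-\binom s2=\binom n2-\binom{2p}2$, the inequality becomes
$\psi(n)\ge s(\psi(n)-\psi(n-1)+1)$. For $s\ge2$ this says
\[ \frac{\psi(n)}{s}\le\frac{\psi(n-1)}{s-1}-\frac1{s-1}. \]
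The harmonic series diverges, so $\psi(n)/n\to-\infty$. This contradicts (L).
\end{proof}

It remains to produce an integer satisfying both conditions.

\subsection{Widely Spaced Sites}

A set of $n$ sites has $n+1$ gaps, counting the two at the ends. For $z=(z_0,\dots,z_n)$,
let $X_n^z$ be the closure of the image of $X_{n+\sum z_i}$ under the deletion of $z_i$
sites from the $i$th gap. These varieties are irreducible, and they can only shrink as $z$
grows. So they equal a fixed variety $Y_n$ once all the $z_i$ are large. Deleting any site
maps $Y_{n+1}$ dominantly to $Y_n$, and by (a) so does condensing it with a variable
parameter. We drop the subscript when the number of sites is clear.

Taking a direct limit of function fields, we obtain a frame $D$ with a site for every
rational number, such that each finite restriction $D_S$ is a generic point of $Y$. Call any
frame with this property {\it generic}. We work in an algebraically closed field large enough
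to supply new indeterminates. Condensing a site of a generic frame with a new indeterminate
gives a generic frame. Every order-preserving bijection of $\Q$ induces an automorphism of
$\kk(D)$. Hence the ranks that we form from $D$ depend only on the relative order of the
sites involved. In particular, if all of $L$ lies to the left of all of $R$, the rank of the
submatrix $D_{L\times R}$ is a function $\rho(|L|,|R|)$.

For a finite set $S$, let $\mathcal N^-(S)$ be the space of $v\in\bigoplus_{j\in S}V_j$ such
that $D(u,v)=0$ for every port $u$ at a site to the left of $S$. Any set $L$ to the left of
$S$ that is large enough in terms of $|S|$ already cuts out this space. So for $m\in S$, the
projection $\mathcal N^-(S)\to V_m$ has kernel $\mathcal N^-(S\setminus m)$. The image can only
grow with $S$, and its dimension depends only on $|S|$. Therefore, for all $S\ni m$ of at least
some size $q_0$, the image is a fixed subspace $F_m^-\subseteq V_m$. Define $\mathcal N^+(S)$
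and $F^+_m$ in the same way from the sites on the right, enlarging $q_0$ if necessary. The
dimensions of $F^\pm_m$ do not depend on $m$. Reversing the order of the sites if necessary,
we assume
\[ \dim F^-\ge\dim F^+ . \]

Condensing another site $m'$ with a new indeterminate does not change $F_m^\pm$. Indeed,
by~(\ref{eq:cond}), a vector in $\mathcal N^\pm(S)$ for the new frame becomes a vector in
$\mathcal N^\pm(S\cup m')$ for $D$ when we add a suitable element of $V_{m'}$. So each new
subspace lies in the old one, and their dimensions agree.

\begin{lemma}\label{lem:pin}
There is a $p_1$ with the following property. Let $L<j<l<R$ lie in $S$, with $|L|,|R|\ge p_1$.
Let $C\in X_{|S|}$ agree with $D$ in every block that involves a site of $L\cup R$. Then
$C_{jl}-D_{jl}$ vanishes on $V_j\times F_l^-$ and on $F_j^+\times V_l$.
\end{lemma}

\begin{proof}
Choose $R'\subseteq R$ of size $q_0$. Take $p_1\ge q_0$ so large that $L$ cuts out
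$\mathcal N^-(l\cup R')$. Any $v\in F_l^-$ extends to a vector $v+v'$ of this space, with $v'$
supported on $R'$. By (c),
\[ {\rm rank}\,C_{(L\cup j)\times(l\cup R')}\le{\rm rank}\,D_{(L\cup j)\times(l\cup R')}
={\rm rank}\,D_{L\times(l\cup R')}={\rm rank}\,C_{L\times(l\cup R')} . \]
So on these columns the rows of $C$ at $j$ are combinations of its rows at $L$, and they
annihilate $v+v'$. For $u\in V_j$ we get $C(u,v)=-C(u,v')=-D(u,v')=D(u,v)$.
The other assertion is symmetric.
\end{proof}

Let $j<l$ be consecutive sites of a finite set $S$. Let $X^\circ$ be the variety $X^z$ in which
$z$ is 0 in the gap between $j$ and $l$, and is so large in every other gap that further
increases make no difference. Condensing $j$ or $l$ merges the empty gap with a large one,
so it maps $X^\circ$ into $Y$. Define
\[ \Phi(S,j,l)=\{\delta : D_S+\delta\in X^\circ\}, \]
where $\delta$ is a bilinear form on $V_j\times V_l$, added to the block $D_{jl}$ and, with the
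opposite sign, to its transpose. This closed set contains 0. From now on,
\begin{center}
$a$ is the least dimension at $0$ of any of the sets $\Phi(S,j,l)$.
\end{center}

\begin{lemma}\label{lem:U}
The integer $a$ satisfies {\rm (U)}.
\end{lemma}

\begin{proof}
Let $C,j,l$ be as in (U). If $p$ is large, we can select a set $S$ in which $j,l$ are consecutive
and placed as in a configuration attaining $a$, leaving many unselected sites in every other gap.
Then $C_S$ is a generic point of some $X^z$ with $Y\subseteq X^z\subseteq X^\circ$. Project $X^z$
by forgetting the block $(j,l)$. The fiber through $D_S$ lies in $D_S+\Phi(S,j,l)$, so it has
dimension at most $a$ at that point. Hence the generic fiber has dimension at most $a$.
\end{proof}

\subsection{From Adjacent Blocks to Distant Blocks}

To prove (L), we use condensation to carry the $a$ degrees of freedom of an adjacent block to
distant blocks.

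Let $S$ be finite, let $j\in S$, and let $M$ be a finite set of sites between $j$ and the next
site of $S$. Give $D$ zero diagonal blocks. Let $D^*$ be $D(y_M)$ with $M$ deleted. For $m\in M$,
let $D^m$ be $D(y_{M\setminus m})$ with $M\setminus m$ deleted. These frames are generic, and
$D^*$ is obtained from $D^m$ by condensing $m$ with a parameter $t\ne0$.

For a form $\delta$ on $V_j\times V_m$, let $[\delta]_m$ be the frame on $S$ that vanishes outside
the rows and columns of $j$ and has
\[ [\delta]_m(u,b)=\delta(u,m_1)D^m(m_2,b)-\delta(u,m_2)D^m(m_1,b) \qquad (u\in V_j). \]
Condensing $m$ in $D^m+\delta$ gives $D^*_S+t[\delta]_m$. This lies in $Y$ whenever $\delta$ lies
in the set $\Phi(S\cup m,j,m)$ formed from $D^m$. Let $\Theta_m$ be the Zariski tangent space of
that set at 0. Then $\dim\Theta_m\ge a$, and $[\delta]_m$ is tangent to $Y$ at $D^*_S$ for every
$\delta\in\Theta_m$.

Suppose $S$ has $q$ sites to the right of $j$. Project the span of all these tangent vectors to
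the $q$ blocks $(j,l)$ with $l>j$, and let $w$ be the dimension of the image.

\begin{lemma}\label{lem:spread}
Suppose that $M$ can be chosen with $w\ge aq-4$ whenever $S$ has at least $p_1$ sites on each side
of $j$. Then {\rm (L)} holds.
\end{lemma}

\begin{proof}
Let $|S|=n$. Choose such a set $M_j$ after each eligible $j$, and form $D^*$ from their union. For
each $j$ we may condense the other sets first, which leaves a generic frame. So all the resulting
vectors are tangent to $Y_n$ at the same generic point. A vector attached to a site $j'<j$ vanishes
on the blocks $(j,l)$ with $l>j$. By this triangularity, the tangent space has dimension at least the
sum of the numbers $w$, which is at least $a\binom n2-O(n)$. A generic point is smooth, so this
bounds $\dim Y_n$, and hence $\dim X_n$, from below.
\end{proof}

\begin{lemma}\label{lem:cases}
Either {\rm (L)} holds, or all of the following hold: $a=1$; the spaces $F_m^-$ and $F_m^+$ are the
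same line, spanned by a vector $e_m$; and the alternating matrices $(D(e_m,e_{m'}))_{m,m'\in M}$ have
rank bounded independently of $M$.
\end{lemma}

\begin{proof}
Condition (L) is trivial if $a=0$. By Lemma~\ref{lem:pin}, this covers the case $\dim F^-=2$.

Suppose $F^-=0$, so that $F^+=0$. Then $\rho(i,k)=2i$ for large $k$, and $\rho(i,k)=2k$ for large $i$.
If one more site on the right does not raise the rank, then no number of further sites does. Hence
$\rho(i,k+1)\ge\min(2i,\rho(i,k)+1)$, and similarly on the left. Induction gives $\rho(q,q)\ge2q-2$.

Take $|M|=q$. Consider the $2q$ rows $D^m(m_1,\cdot)$ and $D^m(m_2,\cdot)$, restricted to the $q$ sites
of $S$ on the right. At $y=0$ they become rows of $D$, so they have rank at least $2q-2$. The map
sending $(\delta_m)_{m\in M}$ to the projection of $\sum_m[\delta_m]_m$ therefore has a kernel of
dimension at most 4. Thus $w\ge aq-4$, and Lemma~\ref{lem:spread} applies.

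Finally suppose $\dim F^-=1$. Let $(o_m,e_m)$ be a basis of $V_m$ of determinant 1 with $e_m\in F^-_m$.
By Lemma~\ref{lem:pin}, each $\delta\in\Theta_m$ satisfies $\delta(\cdot,e_m)=0$. So
\[ [\delta]_m(u,b)=\delta(u,o_m)\,D^m(e_m,b). \]
Let $E_M$ be the matrix with rows $D^m(e_m,\cdot)$ for $m\in M$, whose columns are all the ports to the
right of $M$. Its rank on a set of sites depends only on the size of that set, and increases strictly
until it reaches its final value. If the ranks of the $E_M$ are unbounded, we can therefore choose $M$
so that $q$ of the rows are independent on the $q$ sites of $S$. Then $w\ge aq$, and
Lemma~\ref{lem:spread} applies.

So assume that every $E_M$ has rank at most $c$. Replace $y$ by $\epsilon y$ and expand
$E_M=E_0+\epsilon E_1+\cdots$. The matrix $E_0$ has rows $D(e_m,\cdot)$ and rank at most $c$. For large
$M$, some nonzero combination of the $e_m$ thus lies in $\mathcal N^+(M)$. Hence $e_m\in F_m^+$ for one
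$m$, and so for all $m$. As $\dim F^+\le1$, we get $F^+=F^-$. Lemma~\ref{lem:pin} now gives $a\le1$.

The matrix $(E_M-E_0)/\epsilon$ has rank at most $2c$, so the same is true of $E_1$. By~(\ref{eq:cond}),
row $m$ of $E_1$ is
\[ \sum_{m'\ne m}y_{m'}\bigl(D(e_m,e_{m'})\,D(o_{m'},\cdot)-D(e_m,o_{m'})\,D(e_{m'},\cdot)\bigr). \]
The subtracted terms form a matrix of rank at most $c$. The rows $D(o_{m'},\cdot)$ are independent,
because every component of a vector in $\mathcal N^+(M)$ lies in $F^+$. It follows that
$(D(e_m,e_{m'}))$ has rank at most $3c$.
\end{proof}

\subsection{The Remaining Case}

\begin{lemma}\label{lem:last}
Condition {\rm (L)} also holds in the second alternative of Lemma~\ref{lem:cases}.
\end{lemma}

\begin{proof}
Let $\tau(n)=\dim Y_n$. If each block of each $D_S$ has positive transcendence degree over the other
entries, then $\tau(n)\ge\binom n2$ and we are done. Suppose instead that some block of some $D_S$ is
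algebraic over the other entries. We will contradict $a=1$.

{\it Step 1: adjacent blocks are algebraic.}
Enlarge $S$ to $n+2$ sites. Submodularity gives $\tau(n+2)\le2\tau(n+1)-\tau(n)$ for all large $n$. So
$\tau(n+1)-\tau(n)$ is eventually a constant $b$, and $\tau(n)=O(n)$. Hence, for large sets $L<R$ of equal
size, one of the $|L|^2$ blocks of $D_{L\times R}$ is algebraic over the others.

We now use a standard consequence of stability~\cite[Theorem 5.2.13]{marker}. Take an infinite sequence of
tuples in an algebraically closed field. If the algebraic relations among any finitely many of its terms
depend only on their order, then those relations are invariant under all permutations of the terms. Apply
this to the sequence $(D_{L\times l})_{l>L}$ and to the sequence $(D_{j\times R})_{j<R}$. It shows that the
algebraic block may be taken to join the last site of $L$ to the first site of $R$.

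We may therefore fix a set $O=L\cup R$, with $|L|,|R|\ge p_1$, such that $\tau(n+1)-\tau(n)=b$ for $n\ge|O|$,
and such that $D_{jl}$ is algebraic over the other entries of $D_{O\cup\{j,l\}}$ whenever $L<j<l<R$.

{\it Step 2: substitutions that preserve $Y$.}
Let $S\supseteq O$, let $j\in S$ lie between $L$ and $R$, and let $i$ lie between $j$ and the next site of $S$.
By Lemma~\ref{lem:pin}, $\Phi(S\cup i,j,i)$ lies in the line of forms that vanish when either argument is
$e_j$ or $e_i$. Since $a=1$, it is the whole line. Take the form with $\delta(o_j,o_i)=\lambda/t$, condense
$i$ with parameter $t$, and then set $t=0$. We find that $D_S$ stays in $Y$ when the vector $o_j$ is replaced
by $o_j+\lambda e_i$. The same holds if $i$ lies between $j$ and the previous site of $S$.

For an indeterminate $\lambda$ the new frame is again generic, since it specializes to $D_S$. Its lines
$F^\pm$ at the sites between $L$ and $R$ are unchanged, because the pairings of $L$ with $R$ and with the
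vectors $e$ are unchanged. So the substitution can be repeated.

Let $L<j<I'<m<I''<l<R$, with $I'$ and $I''$ finite. Use the sites of $I'$ from left to right to modify $o_j$,
and then those of $I''$ from right to left to modify $o_l$. As $Y$ is closed, we may specialize the
indeterminates at the end. Thus $D_{O\cup\{j,m,l\}}$ stays in $Y$ under
\begin{equation}\label{eq:subst}
o_j\mapsto o_j+\lambda\chi', \qquad o_l\mapsto o_l+\mu\chi'',
\end{equation}
for all scalars $\lambda,\mu$, all $\chi'$ in the span of the $e_i$ with $i\in I'$, and all $\chi''$ in the
span of the $e_i$ with $i\in I''$.

Pair each $e_i$ with $j<i<l$ against the ports of $\Omega$, $O$, $j$ and $l$, and against every $e_{i'}$ with
$j<i'<l$, putting $D(e_i,e_i)=0$. By hypothesis this matrix has finite rank. The rank of a set of its rows
depends only on the size of the set, so every large enough set of rows spans all of them. We can therefore
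choose $\chi'$ and $\chi''$ to have the same row as $e_m$. In particular,
\[ D(\chi',e_m)=D(\chi'',e_m)=D(\chi',\chi'')=0 . \]

Let $D'$ be the frame on $O\cup\{j,l\}$ obtained from $D$ by condensing $m$ with a new indeterminate $t$. Let
$\alpha_j$ be the frame whose row $o_j$ is $D(e_m,\cdot)$, whose column $o_j$ is $D(\cdot,e_m)$, and which is
otherwise zero. Define $\alpha_l$ likewise. If we apply~(\ref{eq:subst}) and then condense $m$, we obtain
\[ D'+\lambda\bigl(1+tD(\chi',o_m)\bigr)\alpha_j+\mu\bigl(1+tD(\chi'',o_m)\bigr)\alpha_l . \]
This frame lies in $Y$, and the two factors in parentheses are nonzero. Hence
\begin{equation}\label{eq:plane}
D'+\theta\alpha_j+\theta'\alpha_l\in Y \quad\mbox{for all scalars }\theta,\theta'.
\end{equation}

{\it Step 3: closing the gap.}
Let $U_g$ be the variety $X^z$ on $O\cup\{j,l\}$ in which $z$ equals $g$ between $j$ and $l$ and is large
elsewhere. Then $U_g=Y$ for large $g$. We show that $U_{g+1}=Y$ implies $U_g=Y$.

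Let $C$ be a generic point of the variety $X^z$ on $O\cup\{j,m,l\}$ in which $z$ is 0 between $j$ and $m$,
is $g$ between $m$ and $l$, and is large elsewhere. Deleting $m$ gives a generic point of $U_{g+1}=Y$, and
deleting $j$ and $l$ gives a generic point of $Y$. So the entries of $C$ outside the blocks $(j,m)$ and $(m,l)$
have transcendence degree at most $\tau(|O|+2)+b=\tau(|O|+3)$. They specialize to the corresponding entries of
$D$. By Step 1, the latter have transcendence degree exactly $\tau(|O|+3)$. The specialization is therefore an
isomorphism, and we may assume that $C$ and $D$ agree outside these two blocks.

By Lemma~\ref{lem:pin}, they can then differ only in the values at $(o_j,o_m)$ and $(o_m,o_l)$. Condensing $m$
in $C$ with a new indeterminate $t$ thus gives a frame of the form~(\ref{eq:plane}). This frame is a generic
point of $U_g$, so $U_g=Y$.

By descending induction, $X^\circ=U_0=Y$ on $O\cup\{j,l\}$. Step 1 now shows that $\Phi(O\cup\{j,l\},j,l)$ is
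finite, contradicting $a=1$.
\end{proof}

Lemmas~\ref{lem:U}, \ref{lem:cases} and~\ref{lem:last} show that $a$ satisfies both (U) and (L). This
contradicts Lemma~\ref{lem:count}, and Theorem~\ref{thm:local} is proved.

\section{Proof of the Test Set Theorem}\label{sec:test}

Theorem~\ref{thm:local} concerns boundedly many entries of $B$, whereas an expression may involve all of
them. In this section we bridge that difference and give the algorithm.

We compute in $\Q$, or in an extension of $\F_p$ whose size is a sufficiently large polynomial in $|V|$.
Such an extension can be found by exhaustive search. We use the following device twice. Suppose we have
polynomially many points, and polynomially many polynomials of polynomial degree that we can evaluate.
Then we can find one point at which every polynomial is nonzero that is nonzero at some listed point.
To do so, interpolate a curve through the listed points. Each such polynomial has only polynomially many
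roots on the curve, so it suffices to try polynomially many values of the parameter. We call this
{\it merging\/} the points. Over $\Q$, all numbers that arise have polynomial length.

\begin{lemma}\label{lem:ranks}
For fixed $N$, one can find in polynomial time a weighting $x^0$ with $f(x^0)\ne0$ at which every submatrix
of $B$ with at most $N$ rows and $N$ columns has its generic rank.
\end{lemma}

\begin{proof}
Up to sign, each minor of $B$ is the complementary minor of $A$ divided by $\det A$. Consider a square
submatrix $A_{I,J}$. A {\it perfect path-matching\/} for it consists of disjoint paths joining all of
$I\setminus J$ to all of $J\setminus I$, with interior vertices in $I\cap J$, together with a matching of
the rest of $I\cap J$. Cunningham and Geelen~\cite{cg} proved that $\det A_{I,J}$ is nonzero over $\mathbb Z$
if and only if a perfect path-matching exists, and that one can be found in polynomial time. Giving its
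edges weight 1 and all other edges weight 0 makes the determinant $\pm1$, which is nonzero in every
characteristic. Do this for $A$ itself and for the complement of each minor of size at most $N$, and merge
the resulting points.
\end{proof}

Assume $r\ge1$, and choose $s$ so large that
\begin{equation}\label{eq:s}
\Bigl(\frac{4r}{4r+1}\Bigr)^s(s+1)^{2r}(4s^2+1)^r<1 .
\end{equation}
Let $C$ be an alternating matrix on the ports of $s$ sites, and put $\Delta=\det(I+CY)$. Let $\mathcal L(C)$
be the span of the products $\Delta^r\mu$, where $\mu$ is a monomial of degree at most $2r$ in
$y_1,\dots,y_s$ and of degree at most $r$ in the entries of $C(y)$. There are at most $(s+1)^{2r}(4s^2+1)^r$
such products. Each is a polynomial in $y$ of degree at most $4r$ in each variable.

Arrange their coefficients in a matrix, with one column for each monomial in $y$. Its minors form a finite
set $\mathcal P$ of integer polynomials in the entries of $C$, depending only on $r$. The space $\mathcal L(C)$
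contains a nonzero multiple of $y_1\cdots y_s$ if and only if the rank of the matrix drops when the columns
divisible by $y_1\cdots y_s$ are removed. So whether it does depends only on which members of $\mathcal P$
vanish at $C$.

For a set $S$ of $s$ edges, let $B[S](x)$ be the matrix of entries of $B(x)$ on their ports.

\begin{lemma}\label{lem:generic}
If the weights $x$ are independent indeterminates, then $\mathcal L(B[S](x))$ contains no nonzero multiple of
$y_1\cdots y_s$.
\end{lemma}

\begin{proof}
Number the edges of $S$ from 1 to $s$, and put $X=x+y$, with $y$ supported on $S$. We have $C(y)=B[S](X)$ and
$\Delta=f(X)^2/f(x)^2$. So, as a space of polynomials in $X_1,\dots,X_s$, our space is defined over the field
generated by the weights outside $S$.

Let $\mathcal L_i$ be the subspace that vanishes on each of the hyperplanes $X_1=x_1,\dots,X_i=x_i$. Then $x_i$
is transcendental over a field of definition of $\mathcal L_{i-1}$. The rank of the restriction of
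$\mathcal L_{i-1}$ to $X_i=x_i$ is therefore the same for every transcendental value of $x_i$. A polynomial of
degree at most $4r$ in $X_i$ that vanishes at $4r+1$ values is zero, so this rank is at least
$\dim\mathcal L_{i-1}/(4r+1)$. Thus $\dim\mathcal L_i\le\frac{4r}{4r+1}\dim\mathcal L_{i-1}$, and
$\mathcal L_s=0$ by~(\ref{eq:s}).
\end{proof}

Call a weighting $x$ {\it good\/} if $f(x)\ne0$ and, for all $S$ and all $P\in\mathcal P$, the value
$P(B[S](x))$ is nonzero unless it vanishes identically in $x$.

\begin{lemma}\label{lem:good}
If $x$ is good and $h$ is a nonzero expression of degree $r$, then $h(x+y_I)\ne0$ for some set $I$ of fewer
than $s$ edges.
\end{lemma}

\begin{proof}
Take a minimal $I$ with $h(x+y_I)\ne0$, and suppose that it contains a set $S$ of $s$ edges. The weighting
$x'=x+y_{I\setminus S}$ is good, since it specializes to $x$. Let $C=B[S](x')$. For $y$ supported on $S$,
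\[ B(x'+y)=B(x')-B(x')_{\cdot,S}\;Y\,(I-C(y)Y)\;B(x')_{S,\cdot}\,, \]
where the subscript $S$ selects the ports of $S$ and the $I$ in parentheses is the identity matrix. So each entry
of $B(x'+y)$ has degree at most 2 in $y$ and at most 1 in the entries of $C(y)$. Hence $\Delta^rh(x'+y)$ lies in
$\mathcal L(C)$. It is nonzero, and by minimality it vanishes when any one $y_i$ does. But the same members of
$\mathcal P$ vanish at $C$ as at the matrix of Lemma~\ref{lem:generic}. This is a contradiction.
\end{proof}

We can now prove Theorem~\ref{thm:test}. Let $N$ be large enough for Theorem~\ref{thm:local} to hold for every
$P\in\mathcal P$, and find $x^0$ by Lemma~\ref{lem:ranks}. Apply Theorem~\ref{thm:local} with the edges as sites
and with the ports of $S$ as $\Omega$. It shows that each function $P(B[S](x))$ that is not identically zero
remains nonzero when all but some $N$ weights are held at their values in $x^0$.

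By~(\ref{eq:jacobi}), $f^{\deg P+1}P(B[S])$ is a polynomial of degree at most $\deg P+1$ in each weight. So it is
nonzero at a point obtained from $x^0$ by adding, to at most $N$ coordinates, values from a fixed set of more than
$\deg P+1$ field elements. There are polynomially many such points, and polynomially many pairs $(S,P)$. Merging
the points, with $f$ included among the polynomials, gives a good weighting $x$.

Let $H$ consist of the points with $f\ne0$ that are obtained from $x$ by adding, to fewer than $s$ coordinates,
values from a fixed set of $2r+2$ field elements. If $h$ is a nonzero expression of degree $r$, then $f^{r+1}h$ is a
polynomial of degree at most $2r+1$ in each weight. By Lemma~\ref{lem:good} it is nonzero at one of these points,
and the theorem follows.

\section{Congruences and Linearizable Costs}\label{sec:cong}

Many statistics of a matching are polynomials of bounded degree. The numbers of crossings and nestings are quadratic.
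For a permutation with restricted positions, the number of occurrences of a fixed pattern of length $r$ has degree $r$.
Theorem~\ref{thm:rel} lets us prescribe several such statistics at once, modulo a prime power.

\begin{corollary}\label{cor:cong}
Fix a prime power $p^k$ and integers $c$ and $r$. Given $G$ and integer polynomials $q_1,\dots,q_c$ of degree at most
$r$, one can find in deterministic polynomial time a matching satisfying all the congruences
$q_i(M)\equiv0\pmod{p^k}$, or determine that there is none. The same holds for a matching violating at least one of them.
\end{corollary}

\begin{proof}
We may assume that the coefficients are nonnegative. By Lucas' theorem, the product
\[ \prod_{i=1}^c\prod_{j=0}^{k-1}\left(1-\binom{q_i(\xi)}{p^j}^{p-1}\right) \]
is 1 modulo $p$ when all the congruences hold, and is 0 modulo $p$ otherwise. It has degree at most $cr(p^k-1)$. It takes
integer values on $\{0,1\}^E$, so its multilinear form has integer coefficients. Apply Theorem~\ref{thm:rel} over $\F_p$
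to this polynomial, or to 1 minus it.
\end{proof}

A cost function is {\it linearizable\/} if it agrees on all matchings with a polynomial of degree at most 1. A rational
linearizable cost can be minimized by any weighted matching algorithm. For quadratic costs on complete bipartite graphs,
linearizability was decided in~\cite{kp}.

\begin{corollary}\label{cor:lin}
Fix $r$. Given $G$ and a polynomial $q$ of degree at most $r$, one can decide in deterministic polynomial time whether
$q$ is linearizable, and find a linearization if it is. This holds over $\Q$ and modulo any fixed integer $m$.
\end{corollary}

\begin{proof}
Over $\Q$ this is linear algebra with the basis from Theorem~\ref{thm:rel}. Modulo $m$, keep a list of matchings, initially
empty. Solve for a polynomial $\ell$ of degree at most 1 that agrees with $q$ on the list, and stop if there is none. Apply
Corollary~\ref{cor:cong} to $q-\ell$, for each prime power dividing $m$. Either $\ell$ is a linearization, or we find a
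matching at which it fails and add that matching to the list. The admissible $\ell$ form a coset in
$(\mathbb Z/m)^{|E|+1}$, and each addition removes at least half of them. So there are $O(|E|)$ rounds.
\end{proof}

To illustrate the scope of this corollary, take $m=r=2$ and let $q$ count the crossing pairs of edges in the order of the
vertices. A linearization then amounts to a Pfaffian orientation, the object sought in~\cite{mccuaig,ps,rst}. For other $m$
and $q$, the corollary decides whether a weight $\zeta^{q(M)}$, with $\zeta$ a primitive $m$th root of unity, can be
absorbed up to a constant factor into edge weights that are powers of $\zeta$.

\section{Condensation Identities of Plane Graphs}\label{sec:plane}

We return to the identities of~\cite{kuo}. For a plane graph $G$, call a set $U$ of vertices {\it facial\/} if it has even
size and lies on one face. Different facial sets may lie on different faces.

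\begin{corollary}\label{cor:plane}
Fix $c$ and $d$. Given a connected plane graph $G$ with a matching, one can find in deterministic polynomial time a basis
for the homogeneous rational identities of degree $d$ that hold, for all edge weights, among the sums $W(G-U)$ with $U$
facial and $|U|\le c$.
\end{corollary}

\begin{proof}
By~\cite{kast}, $G$ has an orientation, computable in polynomial time, in which every cycle enclosing an even number of
vertices has an odd number of clockwise edges. Absorb its signs into the weights. A cycle in the union of two matchings of
$G-U$ has all of $U$ on one side, so it encloses an even number of vertices of $G$. All the matchings of $G-U$ therefore
have the same sign, and $W(G-U)=\pm\Pf A_{V\setminus U}$. We can find the sign by giving every edge weight 1.

By~(\ref{eq:jacobi}), a form of degree $d$ in these sums, divided by $f^d$, is an expression of degree at most $cd/2$.
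By Theorem~\ref{thm:test}, the form is an identity if and only if it vanishes on the test set. This is a linear system of
polynomial size in its coefficients.
\end{proof}

For $c=4$ and $d=2$, the output spans the identities of~\cite{kuo} for graphs with a matching, together with every other
quadratic identity among these sums that is peculiar to $G$.

\section{Acknowledgments}

Several ideas used here come from earlier work. Improving an evaluation of the Tutte matrix by changing a few weights at a
time is the method of Geelen~\cite{geelen}. The principle behind Lemma~\ref{lem:generic}, that a space of polynomials of
small dimension is detected by few variables after a generic shift, is the rank concentration of Agrawal, Saha and
Saxena~\cite{ass}. Lemma~\ref{lem:count} is modeled on Han's entropy inequality~\cite{han}, and the passage to a limit in
Lemma~\ref{lem:limit} is the usual extraction of indiscernibles in model theory.

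\end{document}
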